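\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\crr}{\operatorname{cr}}

\begin{document}

\title{Sums, products and dilates on sparse graphs:\\ beyond the exponent $7/12$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is an absolute constant $\eta>0$ such that
\[
\max\{|A+_GB|,|A+_G\lambda B|,|A\cdot_GB|\}\gg|G|^{7/12+\eta}
\]
whenever $A,B\subset\R$ are finite, $G\subset A\times B$ and $\lambda\in\R\setminus\{-1,0,1\}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ and $B$ be finite sets of real numbers, and regard $G\subset A\times B$ as a bipartite graph. The sums and products along its edges form the sets
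\[
A+_GB:=\{a+b:(a,b)\in G\},\qquad A\cdot_GB:=\{ab:(a,b)\in G\}.
\]
A sum and a product determine a pair up to order, so one of these sets has at least $(|G|/2)^{1/2}$ elements. Chang \cite{Chang} observed that the exponent $1/2$ is attained by the graph with edges $(\sqrt i+\sqrt j,\sqrt i-\sqrt j)$, where $1\le i,j\le n$. This graph also has only $n$ differences along its edges.

\subsection{Adding a dilate}

Roche-Newton \cite{RN} showed that growth is forced if the differences are replaced by $A+_G\lambda B:=\{a+\lambda b:(a,b)\in G\}$. For $\lambda\notin\{-1,0,1\}$ he proved that\footnote{We write $X\ll Y$, $Y\gg X$ or $X=O(Y)$ if $|X|\le CY$ for an absolute constant $C$, and $X\approx Y$ if $X\ll Y\ll X$. Also $t^+:=\max\{t,0\}$ and $\log^+t:=(\log t)^+$.}
\[
\max\{|A+_GB|,|A+_G\lambda B|,|A\cdot_GB|\}\gg|G|^{6/11}.
\]
He deduced this from the bound of Raz, Sharir and de Zeeuw \cite{RSdZ} for the Elekes--Szab\'o problem. Solymosi and Zahl \cite{SZ} later sharpened that bound, and their theorem raises $6/11$ to $7/12$. To our knowledge, $7/12$ has remained the best exponent. We improve it by a fixed amount.

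\begin{Theorem}\label{thm:main}
There is an absolute constant $\eta>0$ such that, for all finite $A,B\subset\R$, all $G\subset A\times B$ and all $\lambda\in\R\setminus\{-1,0,1\}$,
\[
\max\{|A+_GB|,|A+_G\lambda B|,|A\cdot_GB|\}\gg|G|^{7/12+\eta}.
\]
\end{Theorem}

Neither $\eta$ nor the implied constant depends on $\lambda$. The proof uses a limiting argument, and we do not obtain a numerical value for $\eta$. The exponent cannot exceed $3/4$, by a construction of Alon, Ruzsa and Solymosi \cite{ARS} (see \cite[Section 4]{RN}). We do not decide whether $3/4$ is the truth.

\subsection{Hyperbolas versus unit circles}

The exponent $7/12$ comes from an incidence bound of Szemer\'edi--Trotter strength, applied here to a two-parameter family of hyperbolas. We show that this family admits a power saving over that bound.

A saving of this kind was recently proved for unit circles by OpenAI \cite{OAI}, and our argument follows the same plan. One passes to a nearly dense piece of the configuration with algebraic coordinates. Bounded heights are excluded using complex embeddings. Large heights are analysed with the product formula, in which the contributions of rare events cancel once points and curves are both taken into account. Finally, one differentiates over a field of elements of negligible height. All of these ideas appear in \cite{OAI}.

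The theorem of \cite{OAI} does not apply to our curves, which are multiplicative translates of a hyperbola whose coefficients may have arbitrarily large height. We also carry out the steps differently. An elementary lemma in Hilbert space replaces the entropy and expansion arguments. The height estimates then come from one variance inequality, and the algebraic step uses polynomial interpolation. No result of \cite{OAI} is assumed.

\subsection{Structure of the paper}

Section \ref{sec:ES} states an Elekes--Szab\'o bound for quadratic forms, and the bound for rich hyperbolas on which it rests. Section \ref{sec:proof} deduces Theorem \ref{thm:main}. The bound for rich hyperbolas is proved in sections \ref{sec:heights}--\ref{sec:algebra}. Section \ref{sec:other} gives an application to distinct distances.

\section{The Elekes--Szab\'o problem for quadratic forms}\label{sec:ES}

Elekes and Szab\'o \cite{ES} studied the number of points of a grid $C\times D\times E$ on an algebraic surface which is not a cylinder and does not come from a group law. For real sets of size $n$, the bound of \cite{RSdZ} is $O(n^{11/6})$ and that of \cite{SZ} is $O(n^{12/7})$, with constants depending on the degree. We improve the latter for the graph of a quadratic form.

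\begin{Theorem}\label{thm:Q}
There is an absolute constant $\eta_1>0$ with the following property. Let $Q(X,Y)=q_1X^2+2q_2XY+q_3Y^2$ be a real form with $q_1q_2q_3(q_2^2-q_1q_3)\ne0$. If $C,D,E\subset\R$ are finite and $|C|,|D|\le n$, then
\[
|\{(c,d)\in C\times D:Q(c,d)\in E\}|\ll(n^2|E|)^{4/7-\eta_1}+|E|.
\]
\end{Theorem}

To describe the main tool, fix $m\in\C\setminus\{-1,0,1\}$ and take two copies of the group $(\C^*)^2$. Elements $p=(u,u')$ of the first are called \emph{points}, and elements $\ell=(v,v')$ of the second are called \emph{curves}. We say that $p$ lies on $\ell$ if
\[
\Phi(p,\ell):=uu'+m(uv'+u'v)+vv'=0.
\]
In terms of $(x,x'):=p/\ell=(u/v,u'/v')$, this says that
\begin{equation}\label{curve}
(x+m)(x'+m)=m^2-1,\qquad\text{or equivalently}\qquad x'=-\frac{mx+1}{x+m}.
\end{equation}
In particular $x\notin\{0,-m,-1/m\}$.

\begin{Theorem}\label{thm:rich}
There are absolute constants $r_0\ge2$ and $\gamma\in(0,1)$ such that, for every $m\in\C\setminus\{-1,0,1\}$ and every set $P$ of $n$ points, only $O(n^{2-\gamma})$ curves contain at least $r_0$ points of $P$.
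\end{Theorem}

We record some simple facts. Incidence is preserved by exchanging points with curves, by exchanging primed with unprimed coordinates, and by dividing everything by a fixed element of $(\C^*)^2$. By \eqref{curve}, distinct points on a curve differ in both coordinates. If distinct points $(u_1,u_1')$ and $(u_2,u_2')$ lie on $(v,v')$, then eliminating $v'$ gives
\begin{equation}\label{two}
u_1'(u_1+mv)(mu_2+v)=u_2'(u_2+mv)(mu_1+v).
\end{equation}
This is a quadratic equation for $v$ with leading coefficient $m(u_1'-u_2')\neq0$. Hence two points lie on at most two curves, and two curves share at most two points.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

In this section we assume Theorem \ref{thm:rich}.

\begin{proof}[Proof of Theorem \ref{thm:Q}]
Put $u=c-\tilde c$, $u'=c+\tilde c$, $v=d-\tilde d$ and $v'=d+\tilde d$. The equation $Q(c,d)=Q(\tilde c,\tilde d)$ becomes
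\begin{equation}\label{real}
q_1uu'+q_2(uv'+u'v)+q_3vv'=0.
\end{equation}
After multiplying $(u,u')$ by $\sqrt{q_1}$ and $(v,v')$ by $\sqrt{q_3}$, this is the equation $\Phi=0$ with $m=q_2/(\sqrt{q_1}\sqrt{q_3})\in\C\setminus\{-1,0,1\}$.

\begin{Claim}
Let $P,L\subset(\R^*)^2$ have at most $M$ elements each. Then \eqref{real} has $O(M^\beta)$ solutions in $P\times L$, where $\beta=1+\frac{2-\gamma}{6-2\gamma}<\frac43$.
\end{Claim}

Assume the claim for now, and let $N$ be the number of pairs to be bounded. We use the proximity idea of \cite{SZ}. Put $s=\lfloor N/(C_0|E|)\rfloor$ for a large constant $C_0$. We may suppose that $s\ge1$, and $s\le n$ because $N\le2n|E|$. Split each of $C$ and $D$ into at most $s$ blocks of $O(n/s)$ consecutive elements. Separate the blocks by vertical and horizontal lines which avoid $C\times D$.

Each conic $Q=e$ meets any vertical or horizontal line at most twice, so it enters $O(s)$ of the resulting boxes. If $C_0$ is large, at least $N/2$ of our pairs $(c,d)$ therefore lie in a box containing nine or more pairs with the same value of $Q$. At most eight of these pairs $(\tilde c,\tilde d)$ have $\tilde c=\pm c$ or $\tilde d=\pm d$. Any other one gives a solution of \eqref{real} with non-zero coordinates, and this solution determines $(c,d)$. There are $O(n^2/s)$ possibilities for each of $(u,u')$ and $(v,v')$, so
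\[
N\ll(n^2|E|/N)^\beta.
\]
Since $\beta/(1+\beta)<4/7$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Claim 1]
Through \eqref{real}, the elements of $L$ define distinct irreducible real hyperbolas. Let $t\ge1$. By the polynomial partitioning theorem \cite{GK}, there is an algebraic curve $Z$ of degree $O(t)$ whose complement has $O(t^2)$ components, called cells, each containing $O(M/t^2)$ points of $P$.

At most $O(t)$ hyperbolas are contained in $Z$. Each of the others meets $Z$ in $O(t)$ points and enters $O(t)$ cells. So all but $O(tM)$ incidences occur in a cell in which the hyperbola concerned has at least $r_0$ points of $P$.

In a cell with $n$ points there are $O(n^{2-\gamma})$ such hyperbolas, by Theorem \ref{thm:rich}. The squares of their numbers of points sum to $O(n^2)$, as two points lie on at most two curves. By Cauchy--Schwarz they give $O(n^{2-\gamma/2})$ incidences. The total is thus $O(tM+t^2(M/t^2)^{2-\gamma/2})$, and we take $t=M^{\beta-1}$.
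\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $n$ be the maximum in the statement. The map $(a,b)\mapsto(c,d)=(a+b,a+\lambda b)$ is injective, and
\[
\lambda c^2-(1+\lambda)cd+d^2=-(1-\lambda)^2ab.
\]
The form on the left has $q_1q_2q_3=-\lambda(1+\lambda)/2$ and $q_2^2-q_1q_3=(1-\lambda)^2/4$. Theorem \ref{thm:Q} therefore gives $|G|\ll n^{12/7-3\eta_1}+n$, which proves the result.
\end{proof}

\section{Heights and concentration}\label{sec:heights}

Suppose from now on that Theorem \ref{thm:rich} is false. Then for each large integer $r$ there are a parameter $m$, a set $P$ of $n$ points, and a family $\cL$ of more than $rn^{2-1/r}$ curves which each contain at least $r$ points of $P$. Since $|\cL|\le n^2$, we have $n^{1/r}>r$. All objects below depend on $r$, and limits are taken as $r\to\infty$. A family of curves is \emph{large} if it has $n^{2-o(1)}$ members.

Put $j=\lfloor(\log r)^{1/4}\rfloor$, and mark distinct points $p_1(\ell),\dots,p_j(\ell)\in P$ on each $\ell\in\cL$. For $\cM\subset\cL$, the \emph{pencil} of $\cM$ with index $i$ and point $p$ is $\{\ell\in\cM:p_i(\ell)=p\}$. We regard a pencil as labelled by $(i,p)$. It has at most $2n$ members.

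The conditions on $m$, $P$ and $\cL$ are polynomial equations and inequations over $\Q$. By the Nullstellensatz, we may assume that $m$ and all coordinates lie in a number field $K$.

For a place $\omega$ of $K$, let $|\cdot|_\omega$ extend the usual real or $p$-adic absolute value on $\Q$. The symbol $\sum_\omega$ always includes the weights $[K_\omega:\Q_\omega]/[K:\Q]$. Put $\epsilon_\omega=1$ at archimedean places and $\epsilon_\omega=0$ elsewhere, so that $\sum_\omega\epsilon_\omega=1$. For $z\in K^*$, the product formula states that $\sum_\omega\log|z|_\omega=0$, and the \emph{height} of $z$ is
\[
h(z):=\sum_\omega\log^+|z|_\omega=\frac12\sum_\omega\big|\log|z|_\omega\big|.
\]
We set $h(0)=0$ and use the following standard facts \cite[Chapter 1]{BG}. The height is independent of $K$, and
\[
h(1/z)=h(z),\qquad h(zw)\le h(z)+h(w),\qquad h(z+w)\le h(z)+h(w)+\log2.
\]
A root of a monic polynomial has height at most $\log2$ plus the sum of the heights of the coefficients. The height of a point or curve is the sum of the heights of its two coordinates.

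Order the marked points on each curve so that $h(p_i(\ell)/\ell)$ is non-decreasing in $i$. We first reduce to a single scale of heights.

\begin{Lemma}\label{lem:scale}
After dividing all points and curves by a suitable point, there are $H\ge1+h(m)$ and $\cL_1\subset\cL$, with $|\cL_1|\ge n^{2-4/r}$, such that every $\ell\in\cL_1$ and all of its marked points have height at most $H$, and
\begin{equation}\label{lower}
1+h(m)+h(p_i(\ell)/\ell)\gg H\qquad(2\le i\le j).
\end{equation}
\end{Lemma}

\begin{proof}
Write $\bar h(\cdot)=1+h(m)+h(\cdot)$ and $w(\ell)=\bar h(p_2(\ell)/\ell)$. By Cauchy--Schwarz, at least $|\cL|^2/(2n)$ pairs $(\ell,\tilde\ell)$ satisfy $p_1(\ell)=p_1(\tilde\ell)$ and $w(\tilde\ell)\le w(\ell)$. For such a pair, the point $q=p_2(\tilde\ell)$ has $h(\ell/q)\le3w(\ell)$, and $(\ell,q)$ determines $\tilde\ell$ up to two choices. So a single $q$ works for at least $|\cL|^2/(4n^2)$ curves $\ell$. Keep these curves and divide everything by $q$. Then $\bar h(\ell)\le4w(\ell)$.

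For each point of $P$, choose a kept curve of least height through it, if there is one. Delete the chosen curves, of which there are at most $n$. By the dual of \eqref{two}, every marked point $p$ on a surviving curve $\ell$ has $\bar h(p)\ll\bar h(\ell)$. By \eqref{two} itself, among any two such points there is one with $\bar h(p)\gg\bar h(\ell)$. Thus at least two of them have $\bar h(p)\approx\bar h(\ell)$.

Let $N_s$ count the surviving curves with $2^s\le\bar h(\ell)<2^{s+1}$, and let $n_s$ count the points with $\bar h(p)\approx2^s$, for suitable implied constants. Then $N_s\le n_s^2$ and $\sum_sn_s\ll n$, so $\sum_sN_s\ll n\max_sN_s^{1/2}$. Hence $N_s\gg r^4n^{2-4/r}$ for some $s$. Take these curves, and let $H$ be a large constant multiple of $2^s$.
\end{proof}

Discard the points which are not marked on any curve of $\cL_1$. The next lemma makes the average of a vector-valued function over the marked points almost independent of the curve. It plays the role of the prediction lemma in \cite{OAI}.

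\begin{Lemma}\label{lem:conc}
Let $\cM\subset\cL_1$ have $\rho n^2$ members, and let $\Theta$ map $P$ to the unit ball of a real Hilbert space. Then there are a vector $y$ and a family $\cM'\subset\cM$, with $|\cM'|\ge(\rho/(2j^4))^{2^{j^3}}n^2$, such that
\[
\Big\|\frac1j\sum_{i=1}^j\Theta(p_i(\ell))-y\Big\|^2\le\frac2j\qquad\text{for all }\ell\in\cM'.
\]
\end{Lemma}

\begin{proof}
We maintain a family of curves and, for each $i$, a ball with centre $y_i$ and radius $s_i\le1$ which contains $\Theta(p_i(\ell))$ for every $\ell$ in the family. Initially $y_i=0$ and $s_i=1$. If at least half of the family satisfies
\begin{equation}\label{orth}
\langle\Theta(p_i(\ell))-y_i,\Theta(p_k(\ell))-y_k\rangle\le1/j\qquad\text{for all }i\ne k,
\end{equation}
then we stop, and take these curves and $y=\frac1j\sum_iy_i$.

Otherwise, let $\rho_0n^2$ be the current size. For some fixed $i\ne k$, the inequality \eqref{orth} fails on a set $\mathcal B$ of at least $\rho_0n^2/j^2$ curves. At least $|\mathcal B|^2/n$ pairs $(\ell,\tilde\ell)\in\mathcal B^2$ have $p_i(\ell)=p_i(\tilde\ell)$. Fix the most popular value $q$ of $p_k(\tilde\ell)$ and put $z=\Theta(q)-y_k$, so that $\|z\|\le1$. We obtain at least $|\mathcal B|^2/(2n^2)$ curves $\ell$ with $\langle\Theta(p_i(\ell))-y_i,z\rangle>1/j$. For these,
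\[
\|\Theta(p_i(\ell))-y_i-z/j\|^2\le s_i^2-j^{-2}.
\]
Keep only these curves, move $y_i$ to $y_i+z/j$, and decrease $s_i^2$ by $j^{-2}$. This can happen at most $j^3$ times, and each time the quantity $\rho_0/(2j^4)$ is at worst squared.
\end{proof}

Since $4^{j^3}=o(r)$ and $2j^4\le n^{1/r}$, two successive applications of this lemma to $\cL_1$ leave a large family.

\begin{Lemma}\label{lem:unbounded}
We have $H\to\infty$.
\end{Lemma}

\begin{proof}
For each embedding of $K$ in $\C$, let $\hat p$ and $\hat\ell$ be the unit vectors obtained by normalising the images of $(uu',u,u',1)$ and $(1,mv',mv,vv')$. Before normalisation, the bilinear product of these vectors is $\Phi(p,\ell)$. Let $\Theta(p)$ be the list of Hermitian matrices $\hat p\hat p^*$, with the Hilbert--Schmidt inner product averaged over the embeddings. Then $\|\Theta(p)\|=1$, and the average of $|\hat p\cdot\hat\ell|^2$ over the embeddings equals $\langle\Theta(p),z_\ell\rangle$ for a unit vector $z_\ell$.

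Take distinct curves $\ell,\ell_0$ in the family given by applying Lemma \ref{lem:conc} to $\cL_1$. Since $\langle\Theta(p_i(\ell_0)),z_{\ell_0}\rangle=0$ for all $i$,
\[
\frac1j\sum_i\langle\Theta(p_i(\ell)),z_{\ell_0}\rangle\ll j^{-1/2}.
\]
All terms are non-negative. For all but two $i$, the number $\Phi(p_i(\ell),\ell_0)$ is non-zero and has height $O(H)$. The average of $\log|\hat p_i(\ell)\cdot\hat\ell_0|$ is then at least $-O(H)$, so by Jensen's inequality the $i$th term is at least $e^{-O(H)}$. Hence $H\gg\log j$.
\end{proof}

\section{Cross-ratios have small height}\label{sec:cross}

For curves $\ell_a=(v_a,v_a')$ in a common pencil, put
\[
\crr(\ell_1,\ell_2,\ell_3,\ell_4):=\frac{(v_1-v_2)(v_3-v_4)}{(v_1-v_3)(v_2-v_4)}
\]
if the four curves are distinct, and $\crr:=1$ otherwise. On a pencil $v'$ is a M\"obius function of $v$, so the primed coordinates give the same cross-ratio. This section is devoted to the following lemma.

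\begin{Lemma}\label{lem:cross}
We have $h(m)=o(H)$. Moreover, there are a large family $\cL^*\subset\cL_1$ and nine indices in $\{2,\dots,j\}$ such that $h(\crr)=o(H)$, uniformly over all quadruples in pencils of $\cL^*$ with these indices.
\end{Lemma}

\subsection{Two maps into Hilbert space}

We usually omit the subscript $\omega$, and write $U=\log|u|$, $U'=\log|u'|$, $V=\log|v|$, and so on. For distinct $z,w\in K^*$ define
\[
\delta(z,w):=\log^+\frac{\max\{|z|,|w|\}}{|z-w|},
\]
and by convention put $\delta(z,z)=0$. This quantity is unchanged when both arguments are inverted, or are multiplied by the same number. The product formula and the triangle inequality give
\begin{align}
\sum_\omega\delta(z,w)&=h(z/w)+O(1),\label{pf}\\
\delta(z,w)&\ge\min\{\delta(z,y),\delta(w,y)\}-O(\epsilon)\qquad(z\ne w).\label{ultra}
\end{align}

Let $S(z)$ be the function $(\omega,t)\mapsto1_{t<\log|z|}-1_{t<0}$, where $t\in\R$. In the $L^2$ norm defined by $\sum_\omega\int dt$, we have $\|S(z)-S(w)\|^2=2h(z/w)$.

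Next, given a place $\omega$ and a number $\tau\ge0$, there are vectors $T_\omega(z)$ in a real Hilbert space with $\|T_\omega(z)\|^2=\tau$ and
\begin{equation}\label{T}
\langle T_\omega(z),T_\omega(w)\rangle=\min\{\tau,\delta(z,w)\}+O(\epsilon)\qquad(z\ne w).
\end{equation}
To see this, it suffices to exhibit a suitable positive semidefinite kernel. At a non-archimedean place, integrate over $0<a<\tau$ the indicator of the equivalence relation $|z-w|<e^{-a}|z|$. At an archimedean place, let $\varrho$ be the Euclidean distance between the images of $z$ and $w$ under $z\mapsto(\log|z|,z/|z|)\in\R\times\C$. Then $\log^+(1/\varrho)=\delta(z,w)+O(1)$, and we use the integral of Gaussian kernels
\[
\int_0^\tau\exp(-e^{2a}\varrho^2)\,da=\min\{\tau,\log^+(1/\varrho)\}+O(1).
\]

Given $\tau=\tau_\omega$ at each place, with all but finitely many equal to zero, put $\Psi(z):=2^{-1/2}(S(z),(T_\omega(z))_\omega)$. By \eqref{pf} and \eqref{T},
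\begin{equation}\label{Psi}
\|\Psi(z)-\Psi(w)\|^2=\sum_\omega\tau+\sum_\omega(\delta(z,w)-\tau)^++O(1)\qquad(z\ne w).
\end{equation}

\subsection{A variance inequality}

Put $R=j^{1/5}$ and
\[
\theta:=\epsilon+\big|\log|m|\big|+\big|\log|m^2-1|\big|,\qquad\text{so that}\qquad\sum_\omega\theta\ll1+h(m)\le H.
\]
For $t>0$, let $g_\ell(\omega,t)$ be the proportion of marked points of $\ell$ with $|U|+|U'|>t$. It is an average of indicator functions of squared norm at most $2H$. After rescaling, Lemma \ref{lem:conc} gives $\cL_2\subset\cL_1$ such that $\|g_\ell-g_{\ell_0}\|^2\ll H/j$ for all $\ell,\ell_0\in\cL_2$. Fix $\ell_0\in\cL_2$ and define
\[
\sigma:=R\Big(\theta+\int_0^\infty g_{\ell_0}\,dt\Big),\qquad\tau:=R\sigma.
\]
Then $\sum_\omega\tau\ll R^2H$. By Markov's inequality $g_{\ell_0}\le1/R$ for $t>\sigma$, and therefore
\begin{equation}\label{tail}
\sum_\omega\int_\sigma^\infty g_\ell^2\,dt\ll H/R\qquad(\ell\in\cL_2).
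\end{equation}

Now apply Lemma \ref{lem:conc} to $\cL_2$ and the map $p\mapsto(\Psi(u),\Psi(u'))$, whose squared norm is $O(R^2H)$. This gives a large family $\cL_3\subset\cL_2$.

Choose $\ell\in\cL_3$ and $i,\tilde\imath\in\{1,\dots,j\}$ uniformly and independently. Put $p=p_i(\ell)$ and $\tilde p=p_{\tilde\imath}(\ell)$. Let $\pi$ be the pencil of $\cL_3$ labelled $(i,p)$, and choose $\tilde\ell$ uniformly from $\pi$. Coordinates of $\tilde p$ and $\tilde\ell$ carry tildes. The pairs $(p,\ell)$, $(\tilde p,\ell)$ and $(p,\tilde\ell)$ have the same distribution. The points $p,\tilde p$ are independent and identically distributed given $\ell$, and so are the curves $\ell,\tilde\ell$ given $\pi$. By the choice of $\cL_3$,
\begin{equation}\label{conc}
\|\E[\Psi(u)\mid\ell]-\E\Psi(u)\|^2\ll R^2H/j.
\end{equation}
The construction is symmetric in the two coordinates, so every statement below also holds with primed and unprimed letters exchanged.

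For random quantities $X,Y$ depending on $\omega$, write $X\preceq Y$ if $\E\sum_\omega(X-Y)^+=o(H)$, and $X\simeq Y$ if $X\preceq Y\preceq X$. Lemma \ref{lem:unbounded} gives $\epsilon\simeq0$. The events $\tilde p=p$ and $\tilde\ell=\ell$ have probability at most $1/j$, the latter because $n/|\cL_3|\le1/j$. All quantities that we compare satisfy $\sum_\omega|X|\ll R^2H$, so these events can be ignored.

Let $\Theta$ be $\Psi$ or $S$, and let $\zeta\in\{1,-m,-1/m\}$. Put $a=\Theta(u)$ and $b=\Theta(\zeta v)$, and define $\tilde a,\tilde b$ in the same way from $\tilde u,\tilde v$. Since $b$ is a function of $\ell$, \eqref{conc} gives $\E\langle a-\E a,b-\E a\rangle\ll R^2H/\sqrt j=o(H)$. Hence
\[
\E\|a-b\|^2=\E\|a-\E a\|^2+\E\|b-\E[b\mid\pi]\|^2+\E\|\E[b\mid\pi]-\E a\|^2+o(H).
\]
By conditional independence, the first term on the right is at least $\frac12\E\|a-\tilde a\|^2$, and the second equals $\frac12\E\|b-\tilde b\|^2$. Thus
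\begin{equation}\label{var}
\E\|a-\tilde a\|^2+\E\|b-\tilde b\|^2+2\E\|\E[b\mid\pi]-\E a\|^2\le2\E\|a-b\|^2+o(H).
\end{equation}

\subsection{Proof of Lemma \ref{lem:cross}}

At each place, consider the distribution functions
\[
F(t):=\mathbb P(U\le t),\qquad F_\ell(t):=\mathbb P(U\le t\mid\ell),\qquad F_\pi(t):=\mathbb P(V\le t\mid\pi).
\]

\begin{Claim}\label{cl:m}
We have $h(m)=o(H)$ and $\E\sum_\omega\int\big((F_\ell-F)^2+(F_\pi-F)^2\big)\,dt=o(H)$.
\end{Claim}

\begin{proof}
Put $\kappa=\log|m-1/m|$, so that $|\kappa|\le\theta$. By \eqref{curve},
\begin{equation}\label{puncture}
\delta(x,-m)=\log^+\frac{|m|}{|x+m|}+O(\epsilon)=(\log|x'+m|-\kappa)^++O(\epsilon).
\end{equation}
The same holds with $(1/x,1/x')$ in place of $(x,x')$. Since $\tau+\kappa\ge\log|m|$, it follows that
\[
(\delta(x,-m^{\pm1})-\tau)^+=Y_\pm(p,\ell)+O(\epsilon),\qquad Y_\pm(p,\ell):=(\pm(U'-V')-\tau-\kappa)^+.
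\]
Let $\Delta_\pm=\E\|\E[\Psi(-m^{\pm1}v)\mid\pi]-\E\Psi(u)\|^2$. Apply \eqref{var} with $\Theta=\Psi$, average over $\zeta=-m^{\pm1}$, and substitute \eqref{Psi}. The terms $\sum_\omega\tau$ cancel, leaving
\begin{equation}\label{deep}
\E\sum_\omega\big((\delta(u,\tilde u)-\tau)^++(\delta(v,\tilde v)-\tau)^+\big)+\Delta_++\Delta_-\le\E\sum_\omega(Y_++Y_-)+o(H).
\end{equation}
We will show that the first expectation already accounts for the right-hand side.

Let $Z(p,\ell)=\min\{|U'|,|V'|\}$ if $\max\{|U'|,|V'|\}\ge\tau/4$, and $Z(p,\ell)=0$ otherwise. Then
\[
Z(p,\ell)\le\frac4R(|U'|+|V'|)+(\min\{|U'|,|V'|\}-\sigma)^+.
\]
Given $\ell$, the mean of the last term is at most $\int_\sigma^\infty1_{t<|V'|}\,g_\ell\,dt$. So $Z\simeq0$, by \eqref{tail} and Cauchy--Schwarz.

Let $Y$ be $Y_+$ or $Y_-$, and suppose that $Y(p,\ell)>0$. If $|V'|\ge|U'|$, then $|V'|\ge\tau/4$ and
\[
Y(p,\ell)-Y(\tilde p,\ell)\le\min\{2|V'|,|U'|+|\tilde U'|\}\le Z(p,\ell)+2Z(\tilde p,\ell).
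\]
If $|U'|\ge|V'|$, the corresponding bound holds with $(p,\tilde\ell)$ in place of $(\tilde p,\ell)$. Consequently
\[
Y(p,\ell)\preceq\min\{Y(p,\ell),Y(\tilde p,\ell)\}+\min\{Y(p,\ell),Y(p,\tilde\ell)\}.
\]
At most one of $Y_\pm(p,\ell)$ is non-zero. Applying \eqref{ultra} to $\delta(u/v,\tilde u/v)$ and $\delta(u/v,u/\tilde v)$, with $y=-m^{\pm1}$, we therefore get
\[
Y_++Y_-\preceq(\delta(u,\tilde u)-\tau)^++(\delta(v,\tilde v)-\tau)^+.
\]
Comparison with \eqref{deep} shows that $\Delta_\pm=o(H)$.

In particular $\|\E S(mv)-\E S(v/m)\|^2=o(H)$. Put $s=\big|\log|m|\big|$. At $(\omega,t)$, the function inside this norm has absolute value $\mathbb P(V-s\le t<V+s)$. By Markov's inequality, the integral of this over $|t|\le s+2\E|V|$ is at least $s$. Cauchy--Schwarz now gives
\[
4h(m)^2=\Big(\sum_\omega s\Big)^2\le o(H)\sum_\omega(s+2\E|V|)=o(H^2).
\]
So $h(m)=o(H)$. Since $\|S(-mv)-S(v)\|^2=2h(m)$, the bound for $F_\pi$ follows from $\Delta_+=o(H)$. The bound for $F_\ell$ follows from \eqref{conc}.
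\end{proof}

For real $a,b,c$, the distance from $c$ to the interval with endpoints $a$ and $b$ is
\[
d(c;a,b):=\tfrac12(|c-a|+|c-b|-|a-b|).
\]
The next claim says that a gap principle, of the kind introduced by Mumford \cite{Mumford}, holds with equality.

\begin{Claim}\label{cl:equal}
We have $\delta(u,\tilde u)\simeq d(V';U',\tilde U')$ and $\delta(v,\tilde v)\simeq d(U';V',\tilde V')$.
\end{Claim}

\begin{proof}
By \eqref{puncture}, $\delta(x,-m^{\pm1})=(\pm(U'-V'))^++O(\theta)$, and $\theta\simeq0$ by Claim \ref{cl:m}. So \eqref{ultra} gives
\[
d(V';U',\tilde U')\preceq\delta(u,\tilde u),\qquad d(U';V',\tilde V')\preceq\delta(v,\tilde v),
\]
together with two more relations in which the primes are exchanged. Put $J=\E(h(p/\tilde p)+h(\ell/\tilde\ell))$, apply $\E\sum_\omega$ to the four relations, and add. The left-hand sides give $4\E h(p/\ell)-J$. The right-hand sides give $J+O(1)$, by \eqref{pf}. But \eqref{var}, with $\Theta=S$ and $\zeta=1$, shows that $J\le2\E h(p/\ell)+o(H)$. The total slack in the four relations is therefore $o(H)$.
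\end{proof}

\begin{Claim}\label{cl:spread}
The quantities $b_\omega:=\int F^2(1-F)^2\,dt$ satisfy $\sum_\omega b_\omega=o(H)$.
\end{Claim}

\begin{proof}
Let $\Xi(p,\ell)$ be the average of $\min\{\tau,d(V;U,\tilde U)\}$ over the marked points $\tilde p$ of $\ell$. Then
\[
\Xi(p,\ell)\simeq\langle T_\omega(u'),\E[T_\omega(\tilde u')\mid\ell]\rangle\simeq\langle T_\omega(u'),\E T_\omega(\tilde u')\rangle.
\]
The first step uses Claim \ref{cl:equal} and \eqref{T}, and the second uses \eqref{conc} and Cauchy--Schwarz. The last expression depends on $p$ but not on $\ell$, so $\Xi(p,\ell)\simeq\Xi(p,\tilde\ell)$. Together with Claim \ref{cl:m} and \eqref{tail}, this shows that $\sum_\omega e_\omega=o(H)$, where
\[
e_\omega:=\E\Big(|\Xi(p,\ell)-\Xi(p,\tilde\ell)|+\int\big((F_\ell-F)^2+(F_\pi-F)^2\big)\,dt+\int_\sigma^\infty g_\ell^2\,dt\Big).
\]

Suppose that $\sum_\omega b_\omega/H$ is bounded away from zero along a subsequence. Since $\sum_\omega\E|U|\le2H$, we can choose for each $r$ in the subsequence a place with $b_\omega>0$, in such a way that $\E|U|/b_\omega$ stays bounded and $e_\omega/b_\omega\to0$. Work at this place, and divide all logarithms, as well as $t$, $\sigma$ and $\tau$, by $b_\omega$. We then have $b_\omega=1$ and $e_\omega\to0$, while $\E|U|$ is bounded.

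Along a further subsequence, $F$ converges weakly to a distribution function $F_\infty$. We have $F(1-F)\le\mathbb P(|U|\ge|t|)\le\E|U|/|t|$, so dominated convergence gives $\int F_\infty^2(1-F_\infty)^2=1$. Thus the limiting law is not a point mass. Also $F(1-F)\le\E g_\ell(\omega,|t|)$ for almost every $t$, which gives $1\le2\sigma+2e_\omega$. Hence $\tau=R\sigma\to\infty$.

Both $F_\ell$ and $F_\pi$ converge weakly to $F_\infty$ in probability. Given $\pi$, the value of $U$ is fixed, while $V$ and $\tilde V$ are independent with distribution $F_\pi$. So $(U,V,\tilde V)$ converges in law to three independent samples from $F_\infty$. Define the continuous function
\[
\xi(a,b):=\int_b^a(1-F_\infty)\,dt\quad\text{if }b\le a,\qquad\xi(a,b):=\int_a^bF_\infty\,dt\quad\text{if }a\le b.
\]
When $|U-V|\le\tau$, the quantity $\Xi(p,\ell)$ is given by the formula for $\xi(U,V)$, with $F_\ell$ in place of $F_\infty$. Therefore $\Xi(p,\ell)-\xi(U,V)\to0$ in probability, and so $\xi(U,V)-\xi(U,\tilde V)\to0$ in probability.

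By continuity, $\xi(a,b)=\xi(a,a)=0$ for all $a,b$ in the support of the limiting law. But this support contains two numbers $b<a$, and then $F_\infty<1$ on $[b,a)$, so that $\xi(a,b)>0$. This is a contradiction.
\end{proof}

We can now finish the proof of Lemma \ref{lem:cross}. Choose $\ell_1,\dots,\ell_4$ independently and uniformly from $\pi$. For $a\neq b$, Claim \ref{cl:equal} gives (ignoring coincidences as before)
\begin{align*}
\log|v_a-v_b|&\simeq\max\{V_a,V_b\}-d(U';V_a',V_b')\\
&=\tfrac12(|V_a-V_b|+|V_a'-V_b'|)+\chi_a+\chi_b,
\end{align*}
where $\chi_a=\frac12(V_a-|U'-V_a'|)$. The terms $\chi_a$ cancel in the cross-ratio. Hence $\log|\crr|\simeq\frac12(W+W')$, where
\[
W:=|V_1-V_2|+|V_3-V_4|-|V_1-V_3|-|V_2-V_4|
\]
and $W'$ is its primed version. Write each distance as the measure of the set of $t$ separating the two numbers. The resulting integrand for $W$ has absolute value at most $2$, and it vanishes unless exactly two of the $V_a$ exceed $t$. Thus
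\[
\E|W|\le12\,\E\int F_\pi^2(1-F_\pi)^2\,dt\ll b_\omega+\E\int(F_\pi-F)^2\,dt.
\]
By Claims \ref{cl:m} and \ref{cl:spread}, we conclude that $\E h(\crr)\le\rho^2H$ for some positive $\rho\to0$.

Choose nine indices $i\ge2$ with $\E[h(\crr)\mid i]\le2\rho^2H$. Among the pencils with these indices, those with fewer than ten members contain $O(n)$ curves, which we discard. In each of the others, fix three distinct reference curves such that the average of $h(\crr)$ over the fourth curve is at most twice its average over all quadruples in the pencil. Discard the reference curves too.

By Markov's inequality, all but $O(\rho|\cL_3|)$ of the remaining curves have $h(\crr)\le\rho H$ with the reference curves in each of their nine pencils. Let $\cL^*$ be the family of these curves. The cross-ratio with three fixed curves is a M\"obius function of $v$. So any cross-ratio in one of these pencils of $\cL^*$ is the cross-ratio of four numbers of height at most $\rho H$. Its height is $O(\rho H+1)=o(H)$. \qed

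\section{Proof of Theorem \ref{thm:rich}}\label{sec:algebra}

From now on we use only the nine indices given by Lemma \ref{lem:cross}, and rename them $1,\dots,9$. All of them satisfy \eqref{lower}. Call a function $f:\cM\to\overline\Q$ \emph{$v$-quadratic} if, on each pencil of $\cM$, it agrees with a polynomial in $v$ of degree at most two. The following lemma is in the spirit of the low-degree test of Arora and Sudan \cite{AS}.

\begin{Lemma}\label{lem:agree}
Let $f$ be $v$-quadratic on $\cM\subset\cL^*$. For all but $O(n^{3/2})$ curves $\ell\in\cM$, the nine pencils containing $\ell$ have at least three members each, and their nine polynomials are equal.
\end{Lemma}

\begin{proof}
Pencils with fewer than three members account for $O(n)$ curves. To each other pencil, with point $p=(u,u')$ and polynomial $\varphi$, associate the space curve $\Gamma$ parametrised by
\[
v\mapsto\Big(v,\,-u'\frac{u+mv}{mu+v},\,\varphi(v)\Big).
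\]
It contains $(\ell,f(\ell))$ for each $\ell$ in the pencil. A polynomial of degree $d$ restricts to a rational function on $\Gamma$ whose numerator has degree at most $3d$. There are at most $9n$ pencils, so some non-zero polynomial $g(v,v',z)$ of degree $d\ll\sqrt n$ vanishes on every $\Gamma$.

Let $a(\Gamma)\ge1$ be the least $a$ such that $\partial_z^ag$ does not vanish identically on $\Gamma$. If there is no such $a$, then the irreducible polynomial $\Phi(p,\cdot)$ divides $g$. This happens for at most $d$ points $p$, whose pencils contain $O(dn)$ curves. In any other pencil, $a(\Gamma)$ is the order of vanishing of $g(\ell,\cdot)$ at $f(\ell)$ for all but $3d$ members $\ell$.

So, for all but $O(n^{3/2})$ curves $\ell$, the nine space curves have the same value $a=a(\Gamma)$, and $\partial_z^ag\ne0$ at $(\ell,f(\ell))$. They all lie on the surface $\partial_z^{a-1}g=0$, which near this point is the graph of an analytic function of $(v,v')$.

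Fix such an $\ell$ and rescale so that $\ell=(1,1)$. Put $v=1+t$ and $v'=1+s$, and write the analytic function as $\sum f_{ab}t^as^b$. For a point $p=(x,x')$ on $\ell$, the equation $\Phi(p,(v,v'))=0$ reads $(mx+1)s+(mx'+1)t+ts=0$. That is,
\begin{equation}\label{branch}
s=\frac{\alpha t}{1-\beta t},\qquad\alpha=-\frac{mx'+1}{mx+1},\qquad\beta=-\frac1{mx+1}.
\end{equation}
By \eqref{curve}, the nine marked points give nine distinct points $(\alpha,\beta)$ on the conic
\begin{equation}\label{conic}
\beta^2=(\alpha-1)\beta+\frac{\alpha}{1-m^2},
\end{equation}
which is irreducible because $m\ne0$.

Substitute \eqref{branch} in the power series. The coefficients of $t^3$ and $t^4$ are
\begin{gather*}
\sum_{a+b=3}f_{ab}\alpha^b+(f_{11}\alpha+2f_{02}\alpha^2)\beta+f_{01}\alpha\beta^2,\\
\sum_{a+b=4}f_{ab}\alpha^b+(f_{21}\alpha+2f_{12}\alpha^2+3f_{03}\alpha^3)\beta+(f_{11}\alpha+3f_{02}\alpha^2)\beta^2+f_{01}\alpha\beta^3.
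\end{gather*}
Both vanish at our nine points, since there the substitution gives the polynomial of the pencil. They have degree at most four, so by B\'ezout's theorem they vanish on the conic. Use \eqref{conic} to reduce each to the form $P_0(\alpha)+P_1(\alpha)\beta$. Then $P_0=P_1=0$.

The first expression gives $f_{11}=f_{01}$, $2f_{02}=-f_{01}$ and $f_{03}=0$. The coefficient of $\alpha^3\beta$ in the second gives $3f_{03}+3f_{02}+f_{01}=0$. Hence $f_{01}=f_{11}=f_{02}=0$, and all nine polynomials equal $f_{00}+f_{10}t+f_{20}t^2$.
\end{proof}

We next find one curve at which this conclusion holds for every $f$. A pencil of $\cL^*$ with index $1$ and $s$ members meets at least $s/2$ pencils with index $2$. By convexity and averaging, there are distinct pencils $\pi_1,\pi_2,\pi_3$ with index $2$ such that the union $\cM$ of the pencils with index $1$ meeting all three satisfies
\[
|\cM|\gg|\cL^*|^4/n^6=n^{2-o(1)}.
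\]
In each pencil of $\cM$ with index $1$, fix a member of each of $\pi_1,\pi_2,\pi_3$. Lagrange interpolation at these members expresses any $v$-quadratic function on $\cM$ linearly in terms of nine numbers, namely the coefficients of its polynomials on $\pi_1,\pi_2,\pi_3$.

So the $v$-quadratic functions on $\cM$ form a space of dimension at most nine, as do the $v'$-quadratic functions. Apply Lemma \ref{lem:agree}, and its primed version, to bases of these spaces. We obtain a curve $\ell^*\in\cM$ at which the conclusion holds for all functions in both spaces.

Fix a non-principal ultrafilter on the values of $r$, and let $\mathbb K$ be the corresponding ultrapower of $\overline\Q$. We keep the same names for the ultraproducts of our objects. Let $k\subset\mathbb K$ consist of the classes of sequences with $h(z)/H\to0$ along the ultrafilter. Since $H\to\infty$, the height inequalities of section \ref{sec:heights} show that $k$ is a subfield which is algebraically closed in $\mathbb K$. By Lemma \ref{lem:cross}, it contains $m$ and all cross-ratios in pencils of $\cM$.

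Let $x^*$ be the first coordinate of $p_1(\ell^*)/\ell^*$. By \eqref{lower} and \eqref{curve}, $x^*\notin k$. So $x^*$ is transcendental over $k$. As the characteristic is zero, there is a derivation $\partial:\mathbb K\to\mathbb K$ which vanishes on $k$ and has
\begin{equation}\label{nonzero}
\partial x^*\ne0.
\end{equation}

For four distinct members of a pencil, the equation $\partial\crr=0$ says that
\[
\frac{\partial v_1-\partial v_2}{v_1-v_2}+\frac{\partial v_3-\partial v_4}{v_3-v_4}-\frac{\partial v_1-\partial v_3}{v_1-v_3}-\frac{\partial v_2-\partial v_4}{v_2-v_4}=0.
\]
This is a non-trivial linear condition on the four values $\partial v_a$, and it is satisfied by the values of $1$, $v$ and $v^2$. Hence on each pencil $\partial v$ is a polynomial in $v$ of degree at most two.

The function $\ell\mapsto\partial v$ on $\cM$ is therefore given by the interpolation formula above, applied to nine elements of $\mathbb K$. Choosing representatives for these elements, we see that it is an ultraproduct of functions on the finite families $\cM$. By \L o\'s's theorem, these functions are $v$-quadratic for almost all $r$. The same reasoning applies to $\partial v'$. By the choice of $\ell^*$, there are $a_0,a_1,a_2,b_0,b_1,b_2\in\mathbb K$ such that
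\[
\partial v=a_0+a_1v+a_2v^2,\qquad\partial v'=b_0+b_1v'+b_2v'^2
\]
on all nine pencils containing $\ell^*$.

Let $p=(u,u')$ be the point of one of these pencils, and put $a=\partial u/u-a_1$ and $b=\partial u'/u'-b_1$. For each member of the pencil,
\begin{equation}\label{dx}
\frac{\partial x}x=a-\frac{a_0x}u-\frac{a_2u}x,\qquad\frac{\partial x'}{x'}=b-\frac{b_0x'}{u'}-\frac{b_2u'}{x'}.
\end{equation}
Differentiating \eqref{curve} gives $(mx+1)(x+m)\,\partial x'/x'=(m^2-1)\,\partial x$, and so
\begin{equation}\label{quad}
b(mx+1)(x+m)+\frac{b_0}{u'}(mx+1)^2+b_2u'(x+m)^2=(m^2-1)\Big(ax-\frac{a_0}ux^2-a_2u\Big).
\end{equation}
This holds for at least three values of $x$, so it is an identity. Subtracting the constant coefficient from the coefficient of $x^2$ yields
\[
a_2u-\frac{a_0}u+b_2u'-\frac{b_0}{u'}=0.
\]

The last equation holds at nine points of $\ell^*$. Parametrise the points of $\ell^*$ by $x$. The functions $u$, $1/u$, $u'$ and $1/u'$ then have one simple pole each, at the distinct values $\infty$, $0$, $-m$ and $-1/m$. A non-trivial linear combination of them has at most four zeros, so $a_0=a_2=b_0=b_2=0$. Now \eqref{quad} forces $a=b=0$, and \eqref{dx} gives $\partial x^*=0$. This contradicts \eqref{nonzero} and proves Theorem \ref{thm:rich}. \qed

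\section{Distances between two lines}\label{sec:other}

Purdy asked for the least number of distances between two $n$-point sets which lie on two lines that are neither parallel nor orthogonal. Solymosi and Zahl \cite{SZ} proved the lower bound $\Omega(n^{3/2})$. Theorem \ref{thm:Q} improves this too.

\begin{Theorem}
There is an absolute constant $\eta_2>0$ with the following property. Let $P_1$ and $P_2$ be sets of $n$ points on two lines in $\R^2$ which are neither parallel nor orthogonal. Then there are $\gg n^{3/2+\eta_2}$ distinct distances between $P_1$ and $P_2$.
\end{Theorem}

\begin{proof}
Let $\vartheta$ be the angle between the lines. Let $C$ and $D$ be the sets of signed distances from their intersection to the points of $P_1$ and $P_2$. The squared distances between $P_1$ and $P_2$ form the set $E=Q(C\times D)$, where $Q(X,Y)=X^2-2XY\cos\vartheta+Y^2$. Since $\cos\vartheta\notin\{-1,0,1\}$, Theorem \ref{thm:Q} gives $n^2\ll(n^2|E|)^{4/7-\eta_1}+|E|$, and the result follows.
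\end{proof}

\end{document}
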